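\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\BF}{\mathbb F}
\newcommand{\BG}{\mathbb G}
\newcommand{\BL}{\mathbb L}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BS}{\mathbb S}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CS}{\mathcal S}
\newcommand{\CO}{\mathcal O}
\newcommand{\bs}{\mathbf s}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Heis}{\mathrm{Heis}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{ex}[thm]{Example}

\title[Motives of Deligne--Lusztig Coverings]{Supersingular Motives and the Tate Conjecture for Deligne--Lusztig Coverings of Classical Groups}
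\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14C25, Secondary 14C15, 20C33, 20G40}
\keywords{Deligne--Lusztig Coverings, Tate Conjecture, Motives, Spherical Subgroups, Jacobi Sums}

\begin{document}

\begin{abstract}
For a finite reductive group of classical type, in any characteristic, we prove that the motive of every Deligne--Lusztig covering $Y(\dot w)$ lies in the category generated by a supersingular elliptic curve. This covers all characters of the torus, and hence all Lusztig series. As an application, the conjectures of Tate, Beilinson and Parshin hold in every codimension for the smooth toroidal compactifications of $Y(\dot w)$ and for their products.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over $k=\bar\BF_p$, and let $F$ be the Frobenius map of an $\BF_q$-structure. Fix an $F$-stable maximal torus $T$ in an $F$-stable Borel subgroup $TU$. To an element $w$ of the Weyl group, Deligne and Lusztig \cite{DL76} attach the variety
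$$Y(\dot w)=\{gU\in G/U\mid g^{-1}F(g)\in U\dot wU\}.$$
It is a Galois covering, with group $T^{wF}$, of a subvariety $X(w)$ of the flag variety. The cohomology of the $X(w)$ contains only the unipotent representations of $G^F$, while that of the coverings contains all irreducible representations. A basic problem is to decide how much of this cohomology comes from algebraic cycles. For a smooth projective variety $P$ over a finite field, the {\it Tate conjecture} \cite{Ta65} predicts that the Galois invariants in $H^{2i}(P_k,\BQ_\ell(i))$ are spanned by cycle classes.

The first known case is that of Hermitian hypersurfaces, due to Tate and Thompson \cite{Ta65}. Ohmori \cite{Oh09} proves the conjecture for compactified Coxeter varieties over their natural field of definition. Li and Zhang \cite{LZ22a,LZ22b} prove it for two families that occur in unitary and orthogonal Rapoport--Zink spaces. For arbitrary $w$, the work of Lusztig \cite{Lu98} and of Digne, Michel and Rouquier \cite{DMR07} settles the unipotent principal series part. See Orlik \cite{Or18} for $\GL_n$, and Barinaga \cite{Ba26} for a recent account and for Picard groups. All of these results concern unipotent representations. For the coverings, Dudas \cite{Du09} determines the Gelfand--Graev part of the cohomology through an explicit quotient, which detects only generic representations. To our knowledge, the problem for the full cohomology of $Y(\dot w)$ has remained open.

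This paper solves it for classical groups. We say that $(G,F)$ is of {\it classical type} if all simple factors have type $A$, $B$, $C$ or $D$, and no power of $F$ induces a triality on a factor. There is no condition on the center, on $p$ or on $q$. In particular, spin groups are included.

Let $M(Y)$ be the motive with $\bar\BQ$-coefficients whose realization is the compactly supported cohomology of $Y$. If $E$ is a supersingular elliptic curve, then $h^1(E)=\BS\oplus\BS$, where $\BS^{\otimes2}$ is the Lefschetz motive $\BL$. Let $\CS$ be the category of finite direct sums of the objects $\BS^{\otimes a}[b]$ with $a,b\in\BZ$. A variety $Y(\bs)$ is defined for every word $\bs$ in the simple reflections, and it is $Y(\dot w)$ when $\bs$ is a reduced word for $w$.

\begin{thm}\label{thm:intro}
If $(G,F)$ is of classical type, then $M(Y(\bs))\in\CS$ for every word $\bs$.
\end{thm}

The proof is an induction along the chains
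$$\GL_d\supset\GL_{d-1},\qquad \mathrm{GSpin}_d\supset\mathrm{GSpin}_{d-1},$$
$$\Sp_{2n}\supset\Sp_{2n-2}\ltimes\Heis\supset\Sp_{2n-2}.$$
Let $Y$ and $Y'$ be coverings for two consecutive groups, and let $H$ be the smaller group. We show that the motive of $H^F\backslash(Y\times Y')$ lies in $\CS$. Every irreducible representation of the larger group has a partner such that their tensor product has a nonzero $H^F$-invariant vector. This transfers the theorem from $Y'$ to $Y$.

To compute the quotient, we cut it into pieces indexed by paths of $H$-orbits. Each piece contributes a tensor product of motives of Gauss and Jacobi sums. The individual factors are usually {\it not} supersingular, and the purity of a product of Gauss sums does not by itself provide a cycle. The main step is therefore to construct a function $\Phi$ on orbits that makes the product telescope, using only relations that are induced by correspondences.

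Several ingredients come from earlier work. Computing periods of Deligne--Lusztig representations from orbits goes back to Lusztig \cite{Lu90}. Our rank one analysis follows the pattern of the Hecke modules of Mars and Springer \cite{MS98}. The pairs of groups are those of Gan, Gross and Prasad \cite{GGP12}, and Reeder \cite{Re07} studied the restriction of Deligne--Lusztig characters in this setting. The Jacobi sums are finite analogues of the gamma factors of Sakellaridis \cite{Sa13}. The formula for $\Phi$ has the shape of the Weyl denominator of a Lie superalgebra; for the link between these pairs and superalgebras, see \cite{BFT22}.

Let $\overline Y(\bs)$ be the normalization in $Y(\bs)$ of the Bott--Samelson compactification of $X(\bs)$, studied by Bonnaf\'e and Rouquier \cite{BR09}. It is a toroidal embedding, so it has smooth projective toroidal resolutions. We call these the {\it toroidal compactifications} of $Y(\bs)$.

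\begin{cor}\label{cor:Tate}
Let $P$ be a product of toroidal compactifications of coverings for groups of classical type. For all $i$ and all $\ell\ne p$, the cycle map
$$\mathrm{CH}^i(P)\otimes\BQ_\ell\longrightarrow H^{2i}(P,\BQ_\ell(i))$$
is bijective. Hence the Tate conjecture holds for $P$ over every finite field of definition. Moreover, rational and numerical equivalence agree with rational coefficients (Beilinson's conjecture), and $K_j(P)\otimes\BQ=0$ for $j>0$ (Parshin's conjecture).
\end{cor}

Theorem~\ref{thm:intro} also extends to the varieties that define Lusztig induction from Levi subgroups (Corollary~\ref{cor:par}). We do not treat exceptional groups, for which we have no suitable chain of subgroups.

Section~\ref{sec:pre} collects the facts on motives and defines the coverings, including those for Jacobi groups. Section~\ref{sec:quot} describes the $H$-orbits and computes the motive of the quotient. Section~\ref{sec:main} proves the theorem and its corollaries.

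{\bf Notation.} Varieties and algebraic groups are reduced and defined over $k$. The stabilizer of a point $x$ in a group $H$ is $H_x$. The cocharacter lattice $X_*(T)$ is written additively. We put $\mathfrak X=\BZ_{(p)}/\BZ$.

\section{Motives and Deligne--Lusztig Coverings}\label{sec:pre}

\subsection{Supersingular Motives}

We work with Voevodsky's geometric motives over $k$ with coefficients in $\bar\BQ$; see \cite{CD19}. They contain the Chow motives as a full subcategory. We define $M(Y)$ as the dual of the motive with compact support. It satisfies the K\"unneth formula and is invariant under universal homeomorphisms. A closed subvariety $Y_0$ gives a triangle $M(Y\smallsetminus Y_0)\to M(Y)\to M(Y_0)$. An $\mathbb A^1$-bundle over $Y$ has motive $M(Y)\otimes\BL$. For a finite group $\Delta$ we have $M(Y/\Delta)=M(Y)^\Delta$.

Since $\mathrm{End}(E)\otimes\bar\BQ$ is a matrix algebra, $h^1(E)=\BS\oplus\BS$. The motive $\BS^{\otimes2}$ is a nonzero summand of $\mathrm{Sym}^2h^1(E)=\BL$, so it equals $\BL$. The higher $K$-groups of $k$ and of $E$ are torsion \cite{Qu72,Ha77}, and so is $E(k)$. Therefore
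\begin{equation}\label{eq:hom}
\Hom(\BS^{\otimes a},\BS^{\otimes a'}[b])=
\begin{cases}\bar\BQ& a=a',\ b=0,\\0&\text{otherwise.}\end{cases}
\end{equation}
It follows that $\CS$ is closed under cones, summands and tensor products. Every nonzero object of $\CS$ has an invertible summand.

\begin{lm}\label{lm:torsor}
Let $Y'\to Y$ be a torsor under a solvable linear algebraic group $K$. Let $\Delta$ be a finite group acting on $Y'$ and commuting with $K$, and let $e\in\bar\BQ[\Delta]$ be an idempotent. If $eM(Y')\in\CS$, then $eM(Y)\in\CS$. The converse holds if $K$ is connected.
\end{lm}
\begin{proof}
We may assume that $K$ is finite, $\BG_a$ or $\BG_m$. The first two cases are immediate. In the third, $eM(Y')[1]$ is the cone of the first Chern class $c\colon eM(Y)\otimes\BL\to eM(Y)$, which proves the converse. If this cone lies in $\CS$, so does the cone of every power $c^n$. For large $n$ we have $c^n=0$, and then $eM(Y)$ is a summand of that cone.
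\end{proof}

\subsection{Gauss and Jacobi Motives}

Let $\mathcal L$ be the rank one local system on a variety $D$ given by a character of a finite abelian covering. We write $\int_D\mathcal L$ for the corresponding summand of the motive of the covering. After fixing roots of unity, each $x\in\mathfrak X$ gives a Kummer local system $t^x$ on $\BG_m$. Let $\psi(t)$ be a nontrivial local system on $\BG_a$ attached to the covering $y^p-y=t$. We have $\int_{\BG_a}\psi(t)=0$, and $\int_{\BG_m}t^x=0$ for $x\ne0$. Put
$$g(x)=\int_{\BG_m}t^x\psi(t),\qquad J(x,y)=\int_{t\ne0,1}t^x(1-t)^y.$$

Let $\Sigma$ be the abelian group generated by symbols $[x]$, $x\in\mathfrak X$, with the relations
$$[px]=[x],\qquad[-x]=-[x],\qquad [x]=0\ \text{ if }(p^j+1)x=0\text{ for some }j\geq1.$$
The group $\Sigma$ is free, and in particular torsion-free.

\begin{lm}\label{lm:Gauss}
The motives $g(x)$ are invertible. The category
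$$\CS_c=\CS\otimes\bigotimes_x g(x)^{\otimes n_x}$$
depends only on $c=\sum n_x[x]\in\Sigma$, and $J(x,y)\in\CS_{[x]+[y]-[x+y]}$.
\end{lm}
\begin{proof}
Divide $\BG_m^2$ according to whether the sum of the coordinates vanishes. This gives a triangle
\begin{equation}\label{eq:Jac}
J(x,y)\otimes g(x+y)\to g(x)\otimes g(y)\to\int_{\BG_m}t^{x+y}.
\end{equation}
The motive $g(0)$ lies in $\CS$. So does $J(x,-x)$, by the substitution $t\mapsto t/(1-t)$. Hence $g(x)\otimes g(-x)\in\CS$. Its realization has dimension one, so it is invertible.

Pulling back by $t\mapsto t^p$ gives $g(px)\cong g(x)$. If $(p^j+1)x=0$, then $g(x)$ is a summand of the motive of an open part of the Hermitian curve $y^{p^j}-y=t^{p^j+1}$. The Jacobian of this curve is supersingular, hence isogenous to a power of $E$, so $g(x)\in\CS$. Thus $\CS_c$ is well defined. The last assertion follows from \eqref{eq:Jac}, whose third term vanishes unless $x+y=0$.
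\end{proof}

\subsection{The Varieties $Y(\bs)$}

If $G$ is reductive, put $N=U$ and $Z=1$. For odd $p$ we also allow the {\it Jacobi group} $G=\Sp(V)\ltimes\Heis(V)$. Here $\Heis(V)=V\times k$ has the law
$$(v,t)(v',t')=(v+v',\,t+t'+\tfrac12(v,v')).$$
In this case $TU$ is a Borel subgroup of $\Sp(V)$. If $L$ is the Lagrangian that it stabilizes, we put $N=U\ltimes(L\times0)$ and $Z=0\times k$. We allow products of these groups as well.

In all cases put $A=T\times Z$ and $B=AN$. Then $\tilde X=G/N$ is a right $A$-torsor over $X=G/B$. For a Jacobi group with $\dim V=2n$, a point of $X$ is an {\it affine flag}: an isotropic flag $L_1\subset\dots\subset L_n$ together with a coset $u+L_n$.

Let $s$ be a simple reflection with representative $\dot s$, and let $P_s$ be the group generated by $B$ and $\dot s$. We call the fibers of $X\to G/P_s$ the {\it $s$-fibers}. They are projective lines, except for the last simple reflection of a Jacobi group. In that case an $s$-fiber is the surface of lines in an affine plane. Put
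$$\CO(\dot s)=\{(gN,g'N)\mid g^{-1}g'\in N\dot sN\},$$
and let $\CO(s)$ be its image in $X\times X$. This image consists of the pairs of distinct points, or of non-parallel lines, in a common $s$-fiber. Given $(x,x')\in\CO(s)$ and a lift $y$ of $x$, there is a unique lift $y'$ of $x'$ with $(y,y')\in\CO(\dot s)$. Replacing $y$ by $ya$ replaces $y'$ by $y's(a)$.

For a word $\bs=(s_1,\dots,s_r)$ define
$$Y(\bs)=\{(y_0,\dots,y_r)\in\tilde X^{r+1}\mid (y_{i-1},y_i)\in\CO(\dot s_i),\ y_r=F(y_0)\}.$$
Up to isomorphism it does not depend on the representatives. The group $G^F$ acts on it, and we write
$$M(Y(\bs))=\bigoplus_\rho\rho\otimes M_\rho(\bs),$$
where $\rho$ runs over the irreducible representations. We call $\rho$ {\it admissible} if $Z=1$ or $\rho$ is nontrivial on $Z^F$.

\begin{lm}\label{lm:occur}
Let $G$ be a reductive group or a Jacobi group.
\begin{enumerate}
\item If $\rho$ is trivial, then $M_\rho(\bs)\in\CS$ for all $\bs$.
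\item If $\rho$ is admissible, then $M_\rho(\bs)\ne0$ for some $\bs$.
\end{enumerate}
\end{lm}
\begin{proof}
The variety
$$Y^+=\{(g,n_0,\dots,n_r)\in G\times N^{r+1}\mid g^{-1}F(g)=n_0\dot s_1n_1\cdots\dot s_rn_r\}$$
is a torsor over $Y(\bs)$ under the connected unipotent group $N\times\prod_i(N\cap\dot s_iN\dot s_i^{-1})$. By Lang's theorem, $G^F\backslash Y^+=N^{r+1}$. This proves (1). For reductive $G$, every $\rho$ has nonzero multiplicity in the Euler characteristic of some $Y(\dot w)$ by \cite[Corollary 7.7]{DL76}. This proves (2) in that case.

Now let $G$ be a Jacobi group, and choose the $\dot s_i$ rational. The admissible representations are the $\sigma\otimes\omega$, where $\sigma$ is an irreducible representation of $\Sp(V)^F$ and $\omega$ is a Heisenberg--Weil representation. Let $\Nm(g^{-1}F(g))=F^j(g)g^{-1}$ be the Shintani norm from $G(\BF_{q^j})$ to the conjugacy classes of $G^F$. By the trace formula, and after dualizing $\sigma$ and $\omega$ if necessary, the trace of $F^j$ on $(H^*_c(Y^+)\otimes\sigma\otimes\omega)^{G^F}$ is
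\begin{equation}\label{eq:trace}
\sum_{n_i\in N(\BF_{q^j})}\tr(\sigma\otimes\omega)\bigl(\Nm(n_0\dot s_1n_1\cdots\dot s_rn_r)\bigr).
\end{equation}
Henniart and Wang \cite[Theorem 4.1]{HW13} prove that
$$\tr\,\omega(\Nm(h))=\tr(\omega_j(h)I)\quad\text{for all }h\in G(\BF_{q^j}).$$
Here $\omega_j$ is the corresponding Heisenberg--Weil representation of $G(\BF_{q^j})$ in the Schr\"odinger model, and $I$ is the Galois action on the argument.

In this model the $L$-fixed vectors form the line spanned by the delta function $\delta$ at $0$. This function is fixed by $U$ and by $I$. Summing $\tr(\omega_j(\cdot)I)$ over the $L$-components of the $n_i$ therefore gives
$$|L(\BF_{q^j})|^{r+1}\prod_i(\omega_j(\dot s_i)\delta)(0).$$
This number is independent of the $U$-components. It is nonzero, because each $\dot s_i$ acts, up to a scalar, by a linear substitution or a partial Fourier transform. So \eqref{eq:trace} is a nonzero multiple of the corresponding trace for $\Sp(V)$ and $\sigma$. For a suitable $\bs$ the Euler characteristic for $\sigma$ is nonzero, and then the latter trace is nonzero for some $j$.
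\end{proof}

\section{Motives of the Quotients $H^F\backslash Y(\bs)$}\label{sec:quot}

\subsection{The $H$-Orbits on $X$}

We consider three chains of groups $G_d\supset G_{d-1}$ with compatible Frobenius maps.
\begin{itemize}
\item[(A)] $G_d=\GL(V_d)$, where $V_d=V_{d-1}\oplus ke$. The map $F$ is split or unitary.
\item[(O)] $G_d=\mathrm{GSpin}(V_d)$, where $V_d$ is a nondegenerate quadratic space and $V_{d-1}$ is a nondegenerate hyperplane. Nondegenerate means that the quadric is smooth, and $p=2$ is allowed.
\item[(S)] Here $p$ is odd and $G_{2n}=\Sp(V_{2n})$. The group $G_{2n-1}$ is the stabilizer of a vector $z\ne0$. It is the Jacobi group of $V_{2n-2}$, and its affine flags lie in $\{v\mid(z,v)=1\}/kz$. The subgroup $G_{2n-2}$ fixes an origin of this affine space.
\end{itemize}
Throughout this section $G=G_d\times G_{d-1}$, and $H$ is the diagonal copy of $G_{d-1}$. In case (O) we divide both by the diagonal group of scalars $\BG_m$, so that $H=\SO(V_{d-1})$. A point of $X$ is a pair of flags $x=(L_\bullet,L'_\bullet)$. In case (S) one of the two is affine. In an even orthogonal space, the last member of a flag is taken in a fixed one of the two families.

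Let $e_j$ and $e'_j$ be the coordinate cocharacters attached to $L_j/L_{j-1}$ and $L'_j/L'_{j-1}$. We interlace them:
$$(\eps_1,\dots,\eps_m)=
\begin{cases}
(e_1,-e'_{d-1},e_2,-e'_{d-2},\dots,e_d),\ \ m=2d-1,&\text{in (A)},\\
(e_1,e'_1,e_2,e'_2,\dots),\ \ m=d-1,&\text{in (O), (S)}.
\end{cases}$$
We call the $\eps_i$ the {\it coordinates}. In (O) and (S), the last one belongs to the group of even index.

In (O), we lift the coordinates to elements of $X_*(T)\otimes\BQ$ killed by the ratio of the two spinor norms. All $\eps_i\pm\eps_j$ are then integral. Indeed, for $i-j$ odd they are conjugate to cocharacters of $H$, and the others are sums of these.

For $x\in X$ with lift $\tilde x$, define $\pi_x\colon H_x\to A$ by $h\tilde x=\tilde x\pi_x(h)$. Let $\pi^Z_x$ be its $Z$-component. We call $x$ {\it irrelevant} if $Z\ne1$ and $\pi_x^Z$ maps some subgroup of $H_x$ isomorphically onto $Z$. Otherwise $x$ is {\it relevant}. A relevant point is {\it generic} if $H_x$ contains no nontrivial torus.

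\begin{lm}\label{lm:generic}
The generic points form a single open $H$-orbit, with trivial stabilizers. The number of $H$-orbits on $X$ is finite.
\end{lm}
\begin{proof}
For $d=1$ the variety $X$ is a point and $H=1$. For $d\geq2$ call $x$ {\it degenerate} under the following condition, where $u+L_n$ is the affine Lagrangian in the last line.
\begin{center}
\begin{tabular}{|l|l|}\hline
(A)& $L_1\subset V_{d-1}$ or $e\in L_{d-1}$\\
(O)& $L_1\subset V_{d-1}$\\
(S), $d$ even& $L_1\subset z^\perp$\\
(S), $d$ odd& $L_1\subset u^\perp$\\\hline
\end{tabular}
\end{center}

We first show that a degenerate point is not generic. Suppose that $H$ is reductive. By duality in (A), we may assume that $L_1$ lies in the natural module of $H$. By Bruhat's lemma, some maximal torus of $H$ stabilizes both $L_1$ and $L'_\bullet$. Let $\mu$ be its coordinate cocharacter that scales $L_1$. It acts trivially on $L_1^\perp/L_1$, or on $V_d/L_1$ in (A). Hence it fixes $x$.

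Now consider (S) with $d$ even. Choose the origin on the affine Lagrangian of the second flag, and let $L'$ be the direction of that Lagrangian. Write $L_1=kf$, where $f=v+cz$ and $v\in V_{d-2}$. If $v\notin L'$, we can move the origin along $L'$ to make $c=0$. If $c=0$, the preceding construction gives a cocharacter $\mu$ of $\Sp(V_{d-2})$ fixing $x$. If $v\in L'$ and $c\ne0$, the maps
$$w\mapsto w+t\bigl((w,z)f+(w,f)z\bigr)$$
form a subgroup of $H_x$ on which $\pi_x^Z$ is a nonzero multiple of $t$. Then $x$ is irrelevant.

Next let $x$ be non-degenerate. Its {\it initial datum} is the pair $(L_1,L_{d-1})$ in (A), the vector $z\in L_1$ with $(z,u)=1$ in (S) with $d$ odd, and the line $L_1$ otherwise. By linear algebra and Witt's theorem, $H$ is transitive on the initial data. The stabilizer is the group $H^-$ of the pair $(G_{d-1},G_{d-2})$. Here $V_{d-2}=L_{d-1}\cap V_{d-1}$ in (A), and $V_{d-2}=L_1^\perp\cap V_{d-1}$ in (O). The flag $L'_\bullet$ and the rest of the first flag form a point $x^-$ for this smaller pair, and $H_x=H^-_{x^-}$.

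In (S), the characters $\pi^Z_x$ and $\pi^Z_{x^-}$ agree up to a nonzero scalar. For even $d$ they are defined by the same affine flag. For odd $d$ both extend to the stabilizer in $G_{d-2}$ of the affine flag. A homomorphism from that stabilizer to $\BG_a$ is determined by its values on the transvections $w\mapsto w+t(z,w)z$. On these, $\pi^Z_x$ takes the value $t/2$, since $(u+tz,0)=(u,t/2)(tz,0)$.

So $x$ is generic if and only if it is non-degenerate and $x^-$ is generic. The first assertion follows by induction.

If $G_d$ is reductive, the $H$-orbits correspond to the orbits on its flag variety of the subgroup $B$ of $G_{d-1}$. One of these is open, so they are finite in number by the theorem of Brion and Vinberg; see \cite{Kn95} for arbitrary characteristic. If $G_d$ is a Jacobi group, finiteness follows from Bruhat's lemma, because a maximal torus stabilizing $L_n$ has finitely many orbits on $V_{2n}/L_n$.
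\end{proof}

\begin{lm}\label{lm:fiber}
Let $s$ be a simple reflection with root $\alpha$, and let $R$ be the $s$-fiber through a generic point $x$. Then the stabilizer of $R$ in $H$ contains a subgroup $\Gamma_0$ of one of the following kinds.
\begin{itemize}
\item[(a)] $R$ is a line, and $\Gamma_0=\mu(\BG_m)$ acts on it with weight one. At the two fixed points, $\pi\circ\mu$ equals $\beta$ and $-\beta'$, where $\beta+\beta'=\alpha^\vee$ and
$$\{\beta,\beta'\}=\{\eps_i-\eps_{i+1},\ \eps_{i+1}-\eps_{i+2}\}.$$
In (O) this set may also be $\{\eps_{m-2}-\eps_{m-1},\,\eps_{m-1}+\eps_m\}$ or $\{\eps_{m-1}\pm\eps_m\}$.
\item[(b)] We are in (S), and $s$ changes the sign of $\eps_m$. The group $\Gamma_0=\BG_a$ acts on the line $R$ by translations and maps isomorphically onto $Z$.
\item[(c)] We are in (S), and $s$ changes the sign of $\eps_{m-1}$. The fiber $R$ is the surface of lines in a symplectic plane, and $\Gamma_0$ is the stabilizer in $\SL_2$ of a line $kw$. Its character on $kw$ is its character in the coordinate $\eps_m$. It acts trivially in the coordinates $\eps_i$ with $i<m-1$.
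\end{itemize}
\end{lm}
\begin{proof}
Suppose that $s$ fixes $\eps_1$, and also $\eps_m$ in (A). Then $R$ is a fiber through $x^-$, and we use induction. The coordinates of the smaller pair are $(\eps_2,\dots,\eps_m)$, or $(-\eps_{m-1},\dots,-\eps_2)$ in (A). So, using duality in (A), we may assume that $s$ moves $\eps_1$.

If $s$ is the sign change of $\eps_1$, there are three possibilities. In (O) with $d=3$, take $\Gamma_0=\SO(V_2)$ acting on a conic. In (S) with $d=2$, take $\Gamma_0=H$. In (S) with $d=3$, take the stabilizer of $L'_1$. These give (a), (b) and (c), respectively.

Otherwise $R$ is obtained by moving $L_1$ in the plane $L_2$. In (O) with $d=4$ this plane may belong to either family. The fiber contains a degenerate point $x'$, whose first line $kv$ is $L_2\cap V_{d-1}$, $L_2\cap z^\perp$ or $L_2\cap u^\perp$, according to the case. Since $x^-$ and $x^{--}$ are non-degenerate whenever their index is at least $2$, we have
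$$v\notin L'_{d-2}\ \text{ in (A)},\qquad (v,L'_1)\ne0\ \text{ in (O) and (S)}.$$
The proof of Lemma~\ref{lm:generic} therefore gives a cocharacter $\mu$ fixing $x'$, and $\pi_{x'}\mu=\eps_1-\eps_2$. It scales $v$ and acts trivially on $L_2/kv$, so it has weight one on $R$. At the other fixed point it induces $s(\eps_1-\eps_2)$. This is (a).
\end{proof}

\begin{lm}\label{lm:relevant}
Let $x$ be relevant, and let $S$ be a maximal torus of $H_x$.
\begin{enumerate}
\item The lattice $\pi_xX_*(S)$ has a basis of elements $\pm\eps_i\pm\eps_j$. They involve disjoint pairs of coordinates, and each pair has one coordinate from each flag.
\item On the $S$-fixed subspaces, $x$ induces a generic point $x^S$ for a pair of the same kind.
\item The group $H_x$ is connected and is generated by the conjugates of $S$. In particular, $\pi_x^Z=0$.
\end{enumerate}
\end{lm}
\begin{proof}
The centralizer of $S$ in $H$ is $H'\times\prod_\lambda\GL(V_\lambda)$. Here $\lambda$ runs over the nonzero weights of $S$ on the natural module, taken up to sign in (O) and (S). The group $H'$ belongs to the pair defined by the zero weight spaces. The point $x$ induces two complete flags in each $V_\lambda$, and a relevant point $x^S$ for $H'$. An element of the centralizer fixes $x$ exactly when it fixes all of these.

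Any two flags in $V_\lambda$ are stable under a common maximal torus. As $S$ is maximal, all $V_\lambda$ are lines, $S=\prod\GL(V_\lambda)$, and $x^S$ is generic. This proves (1) and (2). By Lemma~\ref{lm:generic}, it also shows that $S$ is its own centralizer in $H_x$.

Since $\pi_x$ is injective on $S$ and $A$ is commutative, $S$ is even its own normalizer. The conjugacy of maximal tori now shows that $H_x$ is connected. Finally, a connected group is generated by its Cartan subgroups.
\end{proof}

We call the coordinates that do not occur in (1) the {\it free coordinates} of $x$. They depend only on the orbit of $x$. Taken in their order within each flag, they are the coordinates of $x^S$.

\subsection{The Function $\Phi$}

By a {\it character} $\theta$ of $A$ we mean a local system $\mathcal K\boxtimes\psi(\kappa t)$ on $T\times Z$. Here $\kappa\in k$, and $\mathcal K$ is the Kummer local system of a homomorphism $X_*(T)\to\mathfrak X$, which we also denote by $\theta$. We always assume that $\kappa\ne0$ when $Z\ne1$. We write $\theta s$ and $\theta F$ for the pullbacks by $s$ and $F$.

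We say that $\theta$ is {\it compatible} with $x$ if $x$ is relevant and $\theta$ vanishes on $\pi_xX_*(S)$. Then
\begin{equation}\label{eq:stab}
\int_{H_x}\pi_x^*\theta^{-1}\ \text{ lies in $\CS$, and is zero unless $\theta$ is compatible with $x$.}
\end{equation}
For relevant $x$ this follows from Lemma~\ref{lm:relevant}. For irrelevant $x$ we have $H_x\cong\ker\pi_x^Z\times\BG_a$ as a variety, so the integral has the factor $\int_{\BG_a}\psi(\kappa t)=0$.

Write $[\lambda]$ for $[\theta(\lambda)]\in\Sigma$. Define $\Phi_0(\theta)$ in the three cases by
\begin{align*}
\Phi_0^{\rm A}(\theta)&=\sum_{i<j}(-1)^{j-i-1}[\eps_i-\eps_j],\\
\Phi_0^{\rm O}(\theta)&=\sum_{i<j}(-1)^{j-i-1}\bigl([\eps_i-\eps_j]+[\eps_i+\eps_j]\bigr)-\sum_{m-i\text{ odd}}[2\eps_i],\\
\Phi_0^{\rm S}(\theta)&=\Phi_0^{\rm O}(\theta)-\sum_i(-1)^{m-i}[\eps_i].
\end{align*}
These expressions have three properties.
\begin{itemize}
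\item[(P1)] $\Phi_0^{\rm A}$ is invariant under $\eps_i\mapsto-\eps_{m+1-i}$, and $\Phi_0^{\rm O}$ is invariant under $\eps_m\mapsto-\eps_m$.
\item[(P2)] If $\theta(\eps_i-\eps_{i+1})=0$, then deleting $\eps_i$ and $\eps_{i+1}$ does not change $\Phi_0(\theta)$. Indeed, the terms joining them to a third coordinate cancel in pairs. The term $[\eps_i+\eps_{i+1}]$ cancels $-[2\eps_i]$ or $-[2\eps_{i+1}]$, and the terms $[\eps_i]$ and $[\eps_{i+1}]$ have opposite signs.
\item[(P3)] We have $\Phi_0(\theta)-\Phi_0(\theta s)=2c_s(\theta)$, where
$$c_s(\theta)=\begin{cases}
[\beta]+[\beta']-[\beta+\beta']&\text{in (a)},\\
-[\eps_m]&\text{in (b)},\\
[\eps_{m-1}-\eps_m]+[\eps_{m-1}+\eps_m]-[2\eps_{m-1}]+[\eps_{m-1}]&\text{in (c)}.
\end{cases}$$
Indeed, $s$ negates this part of $\Phi_0$ and permutes the remaining terms.
\end{itemize}

For a relevant point $x$, let $\Phi(x,\theta)$ be the expression $\Phi_0(\theta)$ formed with the coordinates of $x^S$, that is, with the free coordinates of $x$. The map $F$ acts on the coordinates as $q$ times the identity or $q$ times a symmetry in (P1). It carries the free coordinates of $x$ to those of $F(x)$. Since $[qy]=[y]$ for all $y\in\mathfrak X$,
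\begin{equation}\label{eq:Frob}
\Phi(F(x),\theta)=\Phi(x,\theta F).
\end{equation}

Let $a,b\in X$, and let $C$ be an $H$-stable subvariety of $\CO(s)\cap(Ha\times Hb)$. A {\it chart} of $C$ is a morphism $\gamma\colon D\to H$ such that
$$H\times D\to C,\qquad(h,t)\mapsto(ha,\,h\gamma(t)b)$$
is an $H$-equivariant torsor under a solvable group followed by a universal homeomorphism. After choosing lifts of $a$ and $b$, define $f\colon D\to A$ by
$$(\tilde a,\ \gamma(t)\tilde b f(t))\in\CO(\dot s).$$
Changing the lifts multiplies $f$ by a constant, and we ignore such constants. The points $a$ and $b$ can be moved within their orbits by translating $\gamma$.

A single orbit has a chart in which $D$ is a point. The whole of $\CO(s)\cap(Ha\times Hb)$ has the {\it tautological chart} $D=\{h\in H\mid(a,hb)\in\CO(s)\}$, with group $H_a\times H_b$. Every other chart below comes from a bijective morphism $H/K\times D\to C$ of smooth irreducible varieties, and such a morphism is a universal homeomorphism.

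\begin{lm}\label{lm:step}
Let $Ha$ and $Hb$ be relevant orbits. Then $\CO(s)\cap(Ha\times Hb)$ has a finite $H$-stable stratification, with a chart for each stratum, such that the following holds. If $\theta$ is compatible with $b$ and $\theta s$ is compatible with $a$, then
$$\int_Df^*\theta\in\CS_c\quad\text{for some $c$ with}\quad 2c=\Phi(b,\theta)-\Phi(a,\theta s).$$
\end{lm}
\begin{proof}
We may assume that $a$ and $b$ lie in one $s$-fiber $R$. Let $\Gamma$ be its stabilizer in $H$. It suffices to stratify the pairs of points of $R$ in a $\Gamma$-stable way. For a stratum that is a single orbit, we must show that $\Phi(b,\theta)=\Phi(a,\theta s)$.

Exchanging the two points replaces $\gamma$ by $\gamma^{-1}$ and $f$ by $s(f)^{-1}$. Since $\Phi(x,\theta^{-1})=-\Phi(x,\theta)$, it is enough to treat one of the two orders.

\smallskip
{\it Case I: $R$ contains a relevant point $x$ whose torus $S$ acts trivially on $R$.}

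The root $\alpha$ is then trivial on $\pi_x(S)$. By Lemma~\ref{lm:relevant}(1), $s$ moves only free coordinates, and $R$ is a fiber through $x^S$. We number the coordinates as for $x^S$, and take $\Gamma_0$ from Lemma~\ref{lm:fiber}.

By Lemma~\ref{lm:relevant}(3), the group $K=H_x$ is connected and acts trivially on $R$. The orbit $\Gamma_0x$ is open in $R$, so $\Gamma$ is connected and equals $\Gamma_0K$. Thus $\Gamma$ and $\Gamma_0$ have the same orbits on $R$.

(a) The pairs in the open orbit form one stratum, with $a=b=x$, $D=\BG_m\smallsetminus\{1\}$ and $\gamma=\mu$. Since $\langle\alpha,\beta\rangle=1$, we can compute $f$ in $\GL_2$, with $\mu(t)=\mathrm{diag}(t,1)$ and $x$ the line through $(1,1)$. The vectors $(1,1)$ and $(t,1)$ have determinant $1-t$, and $\mu(t)$ has determinant $t$. So $f(t)=\mathrm{diag}(1/(1-t),(1-t)/t)$, that is,
$$f(t)=\beta'(t)\,\alpha^\vee(1-t)^{-1}.$$
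By Lemma~\ref{lm:Gauss} the integral lies in $\CS_{c_s(\theta)}$, and (P3) applies.

The other pairs involve a fixed point of $\mu$ and form finitely many orbits. For them, compatibility forces $\theta(\beta)=0$ or $\theta(\beta')=0$, so $c_s(\theta)=0$. By (P1) and (P2), we have $\Phi(b,\theta)=\Phi(x,\theta)$ and $\Phi(a,\theta s)=\Phi(x,\theta s)$. These are equal by (P3).

(b) The fixed point is irrelevant. The remaining pairs form one stratum, with $D=\BG_m$ and $\gamma(t)=t$. After rescaling $t$, we have $f(t)=(\eps_m(t)^{-1},t)$. The integral is $g(-\theta(\eps_m))$, as (P3) requires.

(c) Put $x_1=\theta(\eps_{m-1})$ and $x_2=\theta(\eps_m)$. Only these two coordinates and $Z$ are involved. A lift of a point of $R$ consists of a direction vector $v$, a coset $(u,\zeta)\cdot kv$ in the Heisenberg group of the plane, and a vector $w$ spanning the fixed line. Two lifts lie in $\CO(\dot s)$ when $(v,v')=1$, their cosets meet, and $w=w'$.

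The open orbit consists of the lines that miss the origin and are not parallel to $w$. Over it, the torsor has the $\Gamma_0$-invariant coordinates
$$(v,u),\qquad (v,w)/(v,u),\qquad\zeta_0,$$
where $\zeta_0$ is the value of $\zeta$ above the point at which the line meets $kw$.

Take $\tilde x$ with $(v,w)=1$ and with its coset passing through $(w,0)$. Its neighbors in $\CO(\dot s)$ are parametrized by $(\xi,\eta)\in k^2$. They have direction $v'=w+\xi v$ and pass through $(w+\eta v,-\eta/2)$. There are four possibilities.

If $\xi\ne0$ and $\xi\ne\eta$, the neighbor lies in the open orbit, and
$$f(\xi,\eta)=\Bigl(\xi-\eta,\ \frac{\xi}{\xi-\eta},\ -\frac{\eta^2}{2\xi}\Bigr).$$
Putting $\eta=\xi t$, we obtain
$$\int_Df^*\theta=\int_{\xi\ne0,\ t\ne1}\xi^{x_1}(1-t)^{x_1-x_2}\psi(-\kappa\xi t^2/2).$$
The part $t\ne0$ gives $g(x_1)\otimes J(-2x_1,x_1-x_2)$, which lies in $\CS_{c_s(\theta)}$. The part $t=0$ vanishes unless $x_1=0$. In that case it lies in $\CS$, and $c_s(\theta)=0$. So (P3) applies.

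If $\xi=\eta\ne0$, the neighbor passes through the origin, and compatibility gives $x_1=x_2$. Taking $\gamma(\xi)$ unipotent, we get $f(\xi)=(\xi,1,-\xi/2)$. The integral is $g(x_1)$. Here $c_s(\theta)=[x_1]$, and $\Phi(b,\theta)=\Phi(x,\theta)$ by (P2). So (P3) applies again.

If $\xi=\eta=0$, the neighbor is $kw$, and the stratum is one orbit. Compatibility gives $x_1=-x_2$. Then (P2), applied to $\theta s$, gives $\Phi(x,\theta s)=\Phi(b,\theta)$.

If $\xi=0\ne\eta$, the neighbor is parallel to $kw$ and different from it. Its stabilizer maps onto $Z$, so it is irrelevant by Lemma~\ref{lm:relevant}(3).

Finally, the pairs of lines through the origin form finitely many orbits. For all such lines the free coordinates are $\eps_1,\dots,\eps_{m-2}$, and $s$ fixes them.

\smallskip
{\it Case II: the torus of every relevant point of $R$ acts nontrivially on $R$.}

At each relevant point, $s$ now moves a coordinate that is not free. We claim that $\Phi(b,\theta)=\Phi(a,\theta s)$ in each of the following situations.
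\begin{itemize}
\item[(i)] $a$ and $b$ lie in the same orbit.
\item[(ii)] $(a,b)\in\CO(s)$, and $H_a$ and $H_b$ have a common maximal torus $S$.
\end{itemize}
In (i), if $s$ changes the sign of one coordinate, then it fixes all free coordinates. Otherwise, one of the basis elements $\lambda$ of Lemma~\ref{lm:relevant}(1) has $\langle\alpha,\lambda\rangle=\pm1$. From $\theta(\lambda)=\theta(s\lambda)=0$ we get $\theta(\alpha^\vee)=0$, so $\theta s=\theta$.

In (ii) we have $\pi_b=s\pi_a$ on $S$, so $s$ carries the free coordinates of $a$ to those of $b$, up to sign. It moves at most one of them, and hence preserves their order within each flag. A sign can appear only in (O), on the last free coordinate of the even orthogonal flag. So (P1) proves the claim.

Suppose that $R$ is a line. The image of $\Gamma^\circ$ in $\mathrm{PGL}_2$ contains a torus. If it were a torus, then $\Gamma^\circ$ would fix $a$. A general point $y$ would satisfy $H_y^\circ\subset H_a$, with $\pi_y^Z=\pi_a^Z=0$ on $H_y^\circ$. So $y$ would be relevant, and we would be in Case~I. Hence the image is a Borel subgroup or $\mathrm{PGL}_2$. There are then finitely many orbits of pairs, and each falls under (i) or (ii).

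Suppose that $R$ is a surface. Let $\bar\Gamma$ be the image of $\Gamma^\circ$ in the quotient $\SL_2\ltimes\Heis(k^2)$ of the stabilizer of $R$ in $G$. It contains a maximal torus, and by Lemma~\ref{lm:relevant}(3) it does not contain $Z$. As $p$ is odd, $\bar\Gamma$ is generated by the torus and some of the root subgroups of weights $\pm1,\pm2$. The weights $1$ and $-1$ do not both occur. If at most one weight occurred, a general line would have finite stabilizer in $\bar\Gamma$, and we would be in Case~I. Up to conjugacy, two possibilities remain.

If $\bar\Gamma=\SL_2$, the relevant lines pass through the origin. Their pairs form one orbit, which falls under (i).

Otherwise $\bar\Gamma$ is generated by the stabilizer in $\SL_2$ of an axis $kw$ and by the translations along this axis. The lines parallel to the axis and different from it are irrelevant. The pairs consisting of the axis and a transversal form one orbit, which falls under (ii). The pairs of transversals fall under (i), and those that meet on the axis form one orbit.

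The remaining pairs of transversals form an open stratum. We may assume that the transversals are relevant, so that $\Gamma$ is connected. The stratum is represented by the line $a=kv$, where $(v,w)=1$, together with the lines through $v$ of direction $w+\xi v$, where $\xi\ne0$. The unipotent radical of $\Gamma$ is transitive on the transversals, with connected stabilizers. So, after pulling back $D=\BG_m$ by a power of Frobenius, we obtain a chart with values in this radical and with $b=a$.

Let $\eps$ be the coordinate moved by $s$. The description of $\CO(\dot s)$ in (c) gives $f(\xi)=(\eps(\xi),-1/(2\xi))$, so the integral is $g(-\theta(\eps))$. Both $\theta$ and $\theta s$ are compatible with $a$, so $2\theta(\eps)=0$. Hence the integral lies in $\CS$, as (i) requires.
\end{proof}

\subsection{The Motive of the Quotient}

\begin{pro}\label{pro:quot}
Let $\bs$ be a word for $G$. Let $\chi$ be a character of $Z^F$, nontrivial if $Z\ne1$. Then the $\chi$-part of $M(Y(\bs))^{H^F}$ lies in $\CS$.
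\end{pro}
\begin{proof}
If $r=0$, then $Y(\bs)$ is finite. Assume that $r\geq1$, and let $x_i\in X$ be the image of $y_i$. Stratify $Y(\bs)$ first by the orbits $Ha_i$ of the $x_i$, and then by the strata containing the pairs $(x_{i-1},x_i)$. We use Lemma~\ref{lm:step} when both orbits are relevant, and the tautological chart otherwise. It suffices to treat one stratum $Y_0$.

Let $(D_i,\gamma_i,f_i)$ be its charts. We may take $a_r=F(a_0)$ and $\tilde a_r=F(\tilde a_0)$. Let $Y_1\to Y_0$ be the space of choices of $(g_i,t_i)\in H\times D_i$, for $1\leq i\leq r$, such that
$$(x_{i-1},x_i)=(g_ia_{i-1},\ g_i\gamma_i(t_i)a_i).$$
By Lemma~\ref{lm:torsor}, we may replace $Y_0$ by $Y_1$.

Put $g_{r+1}=F(g_1)$. Define $h_i\in H_{a_i}$ and $u_i\in A$ by
$$g_{i+1}=g_i\gamma_i(t_i)h_i,\qquad y_i=g_{i+1}\tilde a_iu_i.$$
In these variables, the equations of $Y_1$ are
\begin{gather*}
g_1^{-1}F(g_1)=\gamma_1(t_1)h_1\cdots\gamma_r(t_r)h_r,\\
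u_i=\pi_{a_i}(h_i)^{-1}f_i(t_i)\,s_i(u_{i-1}),\qquad u_r=F(u_0).
\end{gather*}
By Lang's theorem, dividing by $H^F$ removes $g_1$ and the first equation. So $H^F\backslash Y_1$ is the covering of $\prod_i(D_i\times H_{a_i})$ given by
$$F(u_0)\cdot(s_r\cdots s_1)(u_0)^{-1}=\prod_{i=1}^r(s_r\cdots s_{i+1})\bigl(f_i(t_i)\,\pi_{a_i}(h_i)^{-1}\bigr).$$
The left side is a separable isogeny of $A$. The characters of its kernel that extend $\chi$ correspond to characters $\theta$ of $A$ with $\theta F=\theta s_r\cdots s_1$. Put $\theta_i=\theta s_r\cdots s_{i+1}$, so that $\theta_{i-1}=\theta_is_i$ and $\theta_0=\theta F$. By the K\"unneth formula, the summand attached to $\theta$ is
$$\bigotimes_{i=1}^r\Bigl(\int_{D_i}f_i^*\theta_i\ \otimes\int_{H_{a_i}}\pi_{a_i}^*\theta_i^{-1}\Bigr).$$

By \eqref{eq:stab}, this vanishes unless $\theta_i$ is compatible with $a_i$ for $1\leq i\leq r$. In that case $\theta_0$ is compatible with $a_0$ as well. By Lemma~\ref{lm:step}, the summand then lies in $\CS_c$, where
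\begin{align*}
2c&=\sum_{i=1}^r\bigl(\Phi(a_i,\theta_i)-\Phi(a_{i-1},\theta_{i-1})\bigr)\\
&=\Phi(F(a_0),\theta)-\Phi(a_0,\theta F).
\end{align*}
This is zero by \eqref{eq:Frob}. As $\Sigma$ is torsion-free, $c=0$.
\end{proof}

\begin{ex}
Take the split pair $(\GL_2,\GL_1)$ and the word of length one. The values of $\theta$ on the coordinates are $(x,y,qx)$, where $(q^2-1)x=0$ and $(q-1)y=0$. The open stratum contributes the class
$$[x-y]+[y-qx]-[x-qx].$$
The first two terms need not vanish, but they cancel because $y-qx=-q(x-y)$. The third is zero because $q+1$ kills $x-qx$.
\end{ex}

\section{Algebraic Cycles}\label{sec:main}

We now carry out the induction along the chains, and then pass to compactifications.

\begin{thm}\label{thm:main}
Let $G$ be a reductive group of classical type or a Jacobi group. Then $M_\rho(\bs)\in\CS$ for every admissible $\rho$ and every word $\bs$. In particular, Theorem~\ref{thm:intro} holds.
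\end{thm}
\begin{proof}
We first treat the groups $G_d$, by induction on $d$. If $G_d$ is commutative, then $Y(\bs)$ is finite. Otherwise, let $\rho$ be an admissible representation of $G_d^F$. By Lemma~\ref{lm:occur}(1), we may assume that $\rho$ is nontrivial.

There is an admissible representation $\sigma$ of $G_{d-1}^F$ such that
$$(\rho\otimes\sigma)^{G_{d-1}^F}\ne0.$$
This is clear if $G_{d-1}$ is reductive. If it is a Jacobi group, then $\rho$ is nontrivial on $Z^F$, because the transvections generate $\Sp_{2n}(\BF_q)$.

By Lemma~\ref{lm:occur}(2), there is a word $\bs'$ for $G_{d-1}$ with $M_\sigma(\bs')\ne0$. By induction this motive lies in $\CS$, so it has an invertible summand $I\in\CS$. Then $M_\rho(\bs)\otimes I$ is a summand of
$$M\bigl(Y(\bs)\times Y(\bs')\bigr)^{G_{d-1}^F},$$
and in (S) the group $Z^F$ acts on this summand by a nontrivial character.

The product $Y(\bs)\times Y(\bs')$ is the variety of the word $\bs\bs'$ for $G_d\times G_{d-1}$. In (O), dividing the group by $\BG_m$ divides the variety by $\BF_q^\times\subset G_{d-1}^F$, which does not change the invariants. So Proposition~\ref{pro:quot} gives $M_\rho(\bs)\otimes I\in\CS$, and hence $M_\rho(\bs)\in\CS$.

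Now let $G$ be any group of classical type, and let $G_{\rm sc}$ be the simply connected cover of its derived group. The description of $Y^+$ as a Lang torsor gives
$$Y_G(\bs)=G^F\times^{G_{\rm sc}^F}Y_{G_{\rm sc}}(\bs).$$
So the theorem for $G_{\rm sc}$ implies the theorem for $G$. The converse holds if $G_{\rm sc}$ is a subgroup of $G$.

By the K\"unneth formula, we may thus assume that $G$ is simply connected and that $F$ permutes its $n$ simple factors cyclically. Concatenating the chains in the factors identifies $Y(\bs)$, up to universal homeomorphism, with the variety of a word for one factor with Frobenius map $F^n$. So we may assume that $G$ is simple.

Then $G$ is the derived group of some $G_d$ in a chain defined over $\BF_q$, unless $G=\Sp_{2n}$ and $p=2$. In that case the bijective isogeny $\SO_{2n+1}\to\Sp_{2n}$ commutes with $F$. It induces universal homeomorphisms of the varieties $Y(\bs)$, so this case follows from (O).
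\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Tate}]
The Bott--Samelson compactification of $X(\bs)$ is smooth and projective. Its boundary has simple normal crossings, and its strata are the $X(\mathbf x)$ for the subwords $\mathbf x$ of $\bs$. The covering is abelian of degree prime to $p$. By Abhyankar's lemma, $\overline Y(\bs)$ is a toroidal embedding without self-intersection.

By \cite[Theorem 1.2]{BR09}, the part of $\overline Y(\bs)$ over $X(\mathbf x)$ is a quotient of $Y(\mathbf x)$ by a finite group. Its motive therefore lies in $\CS$. A regular projective subdivision gives a smooth projective resolution, each stratum of which is a torus torsor over a stratum of $\overline Y(\bs)$; see \cite[Chapter II]{KKMS73}. By Lemma~\ref{lm:torsor}, localization and the K\"unneth formula, $M(P)\in\CS$.

The realization of $\BS^{\otimes a}[b]$ has weight $a$ and lies in degree $a-b$. The cohomology of $P$ is pure, so no shifts occur, and
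$$M(P)\cong\bigoplus_a(\BS^{\otimes a})^{\oplus b_a(P)},$$
where the $b_a(P)$ are the Betti numbers. By \eqref{eq:hom}, the space $\mathrm{CH}^i(P)\otimes\bar\BQ=\Hom(\BL^{\otimes i},M(P))$ has a basis that realizes to a basis of $H^{2i}$. Hence the cycle map is bijective.

Taking Galois invariants gives the Tate conjecture. Poincar\'e duality shows that a numerically trivial class is zero. Finally, $K_j(P)\otimes\bar\BQ=\bigoplus_i\Hom(\BL^{\otimes i},M(P)[-j])$, which vanishes for $j>0$ by \eqref{eq:hom}.
\end{proof}

\begin{cor}\label{cor:par}
Let $G$ be of classical type. Let $Q$ be a parabolic subgroup with unipotent radical $U_Q$ and an $F$-stable Levi subgroup $G'$. Then the motive of
$$Y_Q=\{gU_Q\mid g^{-1}F(g)\in U_QF(U_Q)\}$$
lies in $\CS$. Over any finite field of definition, Frobenius acts semisimply on each $H^i_c(Y_Q,\bar\BQ_\ell)$.
\end{cor}
\begin{proof}
The group $G'$ is again of classical type. Let $Y'$ be the covering for $G'$ attached to an element of its Weyl group. By transitivity \cite[Lemma 3]{Lu76}, $(Y_Q\times Y')/G'^F$ is a covering $Y(\dot w)$ for $G$, so its motive lies in $\CS$.

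Each irreducible representation $\sigma$ of $G'^F$ occurs in some such $Y'$. Its multiplicity motive there has an invertible summand in $\CS$. As in the proof of Theorem~\ref{thm:main}, it follows that the $\sigma^\vee$-part of $M(Y_Q)$ lies in $\CS$.

The decomposition of $M(Y_Q)$ is defined over a finite field on which the Frobenius of $E$ is a scalar. So a power of Frobenius is semisimple, and hence so is Frobenius itself.
\end{proof}

\begin{ex}
Let $G=\Sp_4$, and let $w$ be a Coxeter element. Up to universal homeomorphism, $Y(\dot w)$ is the surface
$$\{v\in k^4\mid (v,Fv)=0,\ (v,F^2v)=1\}.$$
It is a cyclic covering of $X(w)$ of degree $q^2+1$. By Corollary~\ref{cor:Tate}, the Picard number of each toroidal compactification of $Y(\dot w)$ equals its second Betti number.
\end{ex}

\begin{thebibliography}{KKMS73}

\bibitem[Ba26]{Ba26} E. Barinaga, {\it On the Picard group of Deligne--Lusztig varieties}, arXiv:2611.35753.

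\bibitem[BR09]{BR09} C. Bonnaf\'e and R. Rouquier, {\it Compactification des vari\'et\'es de Deligne--Lusztig}, Ann. Inst. Fourier {\bf 59} (2009).

\bibitem[BFT22]{BFT22} A. Braverman, M. Finkelberg and R. Travkin, {\it Orthosymplectic Satake equivalence}, Commun. Number Theory Phys. {\bf 16} (2022).

\bibitem[CD19]{CD19} D.-C. Cisinski and F. D\'eglise, {\it Triangulated categories of mixed motives}, Springer, 2019.

\bibitem[DL76]{DL76} P. Deligne and G. Lusztig, {\it Representations of reductive groups over finite fields}, Ann. of Math. {\bf 103} (1976).

\bibitem[DMR07]{DMR07} F. Digne, J. Michel and R. Rouquier, {\it Cohomologie des vari\'et\'es de Deligne--Lusztig}, Adv. Math. {\bf 209} (2007).

\bibitem[Du09]{Du09} O. Dudas, {\it Deligne--Lusztig restriction of a Gelfand--Graev module}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 42} (2009).

\bibitem[GGP12]{GGP12} W. T. Gan, B. H. Gross and D. Prasad, {\it Restrictions of representations of classical groups: examples}, Ast\'erisque {\bf 346} (2012).

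\bibitem[Ha77]{Ha77} G. Harder, {\it Die Kohomologie $S$-arithmetischer Gruppen \"uber Funktionenk\"orpern}, Invent. Math. {\bf 42} (1977).

\bibitem[HW13]{HW13} G. Henniart and C.-H. Wang, {\it Weil representations over finite fields and Shintani lift}, J. Algebra {\bf 388} (2013); arXiv:1303.5141.

\bibitem[KKMS73]{KKMS73} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, {\it Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[Kn95]{Kn95} F. Knop, {\it On the set of orbits for a Borel subgroup}, Comment. Math. Helv. {\bf 70} (1995).

\bibitem[LZ22a]{LZ22a} C. Li and W. Zhang, {\it Kudla--Rapoport cycles and derivatives of local densities}, J. Amer. Math. Soc. {\bf 35} (2022).

\bibitem[LZ22b]{LZ22b} C. Li and W. Zhang, {\it On the arithmetic Siegel--Weil formula for GSpin Shimura varieties}, Invent. Math. {\bf 228} (2022).

\bibitem[Lu76]{Lu76} G. Lusztig, {\it On the finiteness of the number of unipotent classes}, Invent. Math. {\bf 34} (1976).

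\bibitem[Lu90]{Lu90} G. Lusztig, {\it Symmetric spaces over a finite field}, The Grothendieck Festschrift III, Birkh\"auser, 1990.

\bibitem[Lu98]{Lu98} G. Lusztig, {\it Homology bases arising from reductive groups over a finite field}, Algebraic groups and their representations, Kluwer, 1998.

\bibitem[MS98]{MS98} J. G. M. Mars and T. A. Springer, {\it Hecke algebra representations related to spherical varieties}, Represent. Theory {\bf 2} (1998).

\bibitem[Oh09]{Oh09} J. Ohmori, {\it The Tate conjecture over finite fields for projective schemes related to Coxeter orbits}, Hokkaido Math. J. {\bf 38} (2009).

\bibitem[Or18]{Or18} S. Orlik, {\it The cohomology of Deligne--Lusztig varieties for the general linear group}, Res. Math. Sci. {\bf 5} (2018).

\bibitem[Qu72]{Qu72} D. Quillen, {\it On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. {\bf 96} (1972).

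\bibitem[Re07]{Re07} M. Reeder, {\it On the restriction of Deligne--Lusztig characters}, J. Amer. Math. Soc. {\bf 20} (2007).

\bibitem[Sa13]{Sa13} Y. Sakellaridis, {\it Spherical functions on spherical varieties}, Amer. J. Math. {\bf 135} (2013).

\bibitem[Ta65]{Ta65} J. Tate, {\it Algebraic cycles and poles of zeta functions}, Arithmetical Algebraic Geometry, Harper \& Row, 1965.

\end{thebibliography}

\end{document}
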